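\documentclass[english]{article}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{\texttt{arXiv:#1}}}

\def\ex{\textrm{ex}}
\def\qed{$\hfill\Box$}

\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{A counterexample to Tur\'an's conjecture for $K_5^{(3)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tur\'an conjectured that the complete 3-graph $K_s^{(3)}$ has Tur\'an density $1-4/(s-1)^2$. We prove that this is false for every $s\geq 5$. In particular $\pi(K_5^{(3)})>3/4$, so the balanced complete bipartite 3-graph is not the largest $K_5^{(3)}$-free 3-graph, even asymptotically. The construction is explicit and can be checked by hand. The case $s=4$ remains open.
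\end{abstract}

\section{Introduction}
An \emph{$r$-graph} $G$ consists of a finite set of \emph{vertices} and a family of $r$-element sets of vertices, called \emph{edges}. We write $e(G)$ for the number of edges. The \emph{complete} $r$-graph $K_s^{(r)}$ has $s$ vertices and all $\binom{s}{r}$ possible edges.

For an $r$-graph $F$, let $\ex(N,F)$ be the largest number of edges in an $r$-graph on $N$ vertices that is \emph{$F$-free}, meaning that it contains no copy of $F$. Katona, Nemetz and Simonovits \cite{KNS} observed that $\ex(N,F)/\binom{N}{r}$ is non-increasing in $N$. Its limit $\pi(F)$ is the \emph{Tur\'an density} of $F$. For complete 2-graphs this was found in 1941.

\begin{thm}[Tur\'an \cite{T1}]
If $s\geq 3$ then $\pi(K_s^{(2)})=1-1/(s-1)$.
\end{thm}

For 3-graphs only a few Tur\'an problems have been solved. Two examples are Bollob\'as's theorem on cancellative 3-graphs \cite{B} and its extension by Sanitt and Talbot \cite{ST}. The original problem, to determine $\pi(K_s^{(r)})$, has not been solved for any $s>r\geq 3$, and Erd\H os \cite{E} offered a prize for a single case.

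It is convenient to work with complements. Call a 3-graph an \emph{$s$-cover} if every set of $s$ vertices contains an edge. The $s$-covers are exactly the complements of the $K_s^{(3)}$-free 3-graphs.

A complete 3-graph is a 3-cover. Tur\'an obtained a 4-cover from three equal classes $V_1,V_2,V_3$ by taking the triples inside a class, and the triples with two vertices in $V_i$ and one in $V_{i+1}$ (indices modulo 3). Disjoint unions of these two examples give $s$-covers of asymptotic density $4/(s-1)^2$ for every $s\geq 3$. He believed that this could not be improved.

\begin{conj}[Tur\'an \cite{T2}]\label{turan:conj}
If $s\geq 4$ then $\pi(K_s^{(3)})=1-4/(s-1)^2$.
\end{conj}

The two best known cases are $\pi(K_4^{(3)})=5/9$ and $\pi(K_5^{(3)})=3/4$. In the second, the proposed extremal example is the \emph{balanced complete bipartite} 3-graph $B(N)$, whose edges are the triples meeting both parts of an equipartition of $N$ vertices. The surveys of Sidorenko \cite{S} and Keevash \cite{K} describe many other constructions of the conjectured density. They include examples of Sur\'anyi, Kostochka and Sidorenko showing that $\ex(N,K_5^{(3)})>e(B(N))$ for odd $N\geq 9$, but these gain only in lower order terms. The best upper bounds come from flag algebra computations. These give $\pi(K_5^{(3)})<0.77$ (see \cite{BCL}); for $s=4$ see \cite{R,J}.

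We start from a known source of 5-covers (see \cite{S}). Colour the pairs of a set red and blue. Five vertices form a \emph{pentagon} if their red pairs form a 5-cycle, in which case so do their blue pairs. Any five vertices with no monochromatic triangle form a pentagon, since each of them has at most two neighbours of each colour among the other four. Hence the monochromatic triangles of a colouring with no pentagon form a 5-cover. They are counted by the following identity.

\begin{thm}[Goodman \cite{G}]\label{good:thm}
If the pairs of an $N$-set are coloured red and blue, and each vertex $v$ lies in $d(v)$ red pairs, then the number of monochromatic triangles is
\[
\frac{N(N-1)(N-5)}{24}+\frac12\sum_v\left(d(v)-\frac{N-1}{2}\right)^2.
\]
\end{thm}

So a cover of this kind has asymptotic density at least $1/4$, as the conjecture predicts. We construct a colouring with no pentagon in which some monochromatic triangles are not needed, and in which these outnumber the contribution of the sum in Theorem \ref{good:thm}. This leads to our main result.

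\begin{thm}\label{main:thm}
If $s\geq 5$ then
\[
\pi(K_s^{(3)})\geq 1-\frac{4-10^{-15}}{(s-1)^2}.
\]
Thus Conjecture \ref{turan:conj} is false for every $s\geq 5$. In particular $\pi(K_5^{(3)})>3/4$ and $\pi(K_6^{(3)})>21/25$.
\end{thm}

Since $e(B(N))=(3/4+o(1))\binom{N}{3}$, the case $s=5$ has the following consequence.

\begin{cor}
There is a constant $c>0$ such that $\ex(N,K_5^{(3)})\geq e(B(N))+cN^3$ for all sufficiently large $N$, even or odd.
\end{cor}

\section{Tur\'an density}
\emph{Proof of Theorem \ref{main:thm}:} Let $t$ be a positive multiple of 100 and put $n=10^5t$. All asymptotic notation refers to $t\to\infty$ with $s$ fixed. Tur\'an's $(k+1)$-cover on $kn$ vertices has $\frac23kn^3+O(t^2)$ edges. The next lemma improves on this for two values of $k$.

\begin{lemma}\label{key:lem}
For $k=4$ and $k=5$ there is a $(k+1)$-cover $G_k$ with $kn$ vertices and
\[
e(G_k)=\tfrac23kn^3-2.28\,t^3+O(t^2).
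\]
\end{lemma}

Let $G_2$ be the complete 3-graph on $2n$ vertices. It is a 3-cover with $\frac43n^3+O(t^2)$ edges.

Now put $k=s-1\geq 4$ and $g=\lfloor k/4\rfloor\geq 1$. Then $k$ is one of
\[
4g,\qquad 4(g-1)+5,\qquad 4g+2,\qquad 4(g-1)+5+2.
\]
In each case $k=k_1+\dots+k_m$, where $g$ of the terms are 4 or 5 and any remaining term is 2. Let $G$ be the disjoint union of $G_{k_1},\dots,G_{k_m}$. A set of $k+1$ vertices has at least $k_i+1$ vertices in $G_{k_i}$ for some $i$, so $G$ is an $s$-cover. It has $kn$ vertices and $\frac23kn^3-2.28\,gt^3+O(t^2)$ edges. As $k\leq 4g+3\leq 7g$, we obtain
\[
\lim_{t\to\infty}\frac{e(G)}{\binom{kn}{3}}=\frac{4}{k^2}-\frac{13.68\,g}{10^{15}k^3}\leq\frac{4-10^{-15}}{k^2}.
\]
The complement of $G$ is $K_s^{(3)}$-free, and the theorem follows. \qed

\medskip
To prove Lemma \ref{key:lem} we need to describe our colouring. Take two disjoint sets $L$ and $R$, called the \emph{sides}, each of size $2n$. Partition them into \emph{classes}
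\begin{align*}
L&=A\cup B\cup C\cup L_0,\\
R&=X_1\cup\dots\cup X_6\cup Y_1\cup\dots\cup Y_{1600}\cup Z_1\cup\dots\cup Z_{1600}\cup R_0,
\end{align*}
of sizes
\begin{gather*}
|A|=t,\qquad |B|=16t,\qquad |C|=43t,\\
|X_1|=|X_4|=5t,\qquad |X_2|=|X_3|=6t,\qquad |X_5|=|X_6|=11t,\\
|Y_j|=t/100,\qquad |Z_j|=59t\qquad(1\leq j\leq 1600).
\end{gather*}
The classes $L_0$ and $R_0$ consist of the remaining vertices. Write $X$, $Y$ and $Z$ for the unions of the $X_i$, the $Y_j$ and the $Z_j$ respectively. Then $|X|=44t$, $|Y|=16t$ and $|Z|=94400t$, so $|R_0|>n$.

Pairs inside a side are red and pairs between the sides are blue, with the following exceptions.
\begin{itemize}
\item[(E1)] Inside $L$, a pair is blue if one of its vertices is in $B$ and the other is in $A\cup B\cup C$.
\item[(E2)] Inside $R$, the blue pairs are those between $X_i$ and $X_{i+1}$ (indices modulo 6), those inside $X_2$, those inside $X_3$, and those between $Y_j$ and $Z_j$ for each $j$.
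\item[(E3)] Between the sides, the red pairs are those from $A$ to $X_1\cup X_2\cup X_3\cup X_4$, those from $B$ to $X\cup Y$, and those from $C$ to $Y$.
\end{itemize}
We call a triple \emph{special} if it has one vertex in each of $A$, $X_1$ and $X_4$. Every special triple is a red triangle, and there are $25t^3$ of them. Lemmas \ref{struct:lem} and \ref{count:lem} contain everything that we need to know about this colouring.

\begin{lemma}\label{struct:lem}
The following sets contain a monochromatic triangle.
\begin{itemize}
\item[(i)] Every set of four vertices of $L\cup R_0$ with at most one vertex in $R_0$.
\item[(ii)] Every set of five vertices.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] every set of five vertices that contains a special triple also contains a monochromatic triangle that is not special.
\end{itemize}
\end{lemma}

\begin{lemma}\label{count:lem}
The number of monochromatic triangles is $\frac83n^3+22.72\,t^3+O(t^2)$.
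\end{lemma}

\emph{Proof of Lemma \ref{key:lem}:} Let $G_4$ be the 3-graph on $L\cup R$ whose edges are the monochromatic triangles that are not special. It is a 5-cover by Lemma \ref{struct:lem} (ii) and (iii). By Lemma \ref{count:lem},
\[
e(G_4)=\tfrac83n^3+22.72\,t^3-25t^3+O(t^2)=\tfrac83n^3-2.28\,t^3+O(t^2).
\]

To obtain $G_5$ we replace $R$ by a copy of Tur\'an's three-class cover, keeping our modifications inside one of the three classes. Choose $R_2\subseteq R_0$ of size $n$, let $R_1=R\setminus R_2$, and let $R_3$ be a set of $n$ new vertices. Starting from $G_4$, delete all triples with two vertices in $R_2$ and one in $R_1$. Then add all triples with
\begin{itemize}
\item two vertices in $R_2$ and one in $R_3$, or
\item two vertices in $R_3$ and one in $R_1$, or
\item three vertices in $R_3$.
\end{itemize}
A vertex of $R_0$ is red to every other vertex of $R$, so all $n\binom{n}{2}$ deleted triples were edges of $G_4$. Hence
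\[
e(G_5)=e(G_4)+n\binom{n}{2}+\binom{n}{3}=\tfrac{10}{3}n^3-2.28\,t^3+O(t^2).
\]

It remains to show that every set $S$ of six vertices contains an edge of $G_5$. All triples inside $R_2$ and all triples inside $R_3$ are edges, so we may assume that $|S\cap R_2|\leq 2$ and $|S\cap R_3|\leq 2$.

\textbf{Case (i):} $|S\cap R_2|=2$.

If $S$ meets $R_3$ then it contains an added edge. Otherwise remove one vertex of $R_2$ from $S$. The other five vertices contain an edge of $G_4$. This edge has at most one vertex in $R_2$, so it was not deleted.

\textbf{Case (ii):} $|S\cap R_2|\leq 1$ and $|S\cap R_3|\leq 1$.

At least five vertices of $S$ lie in $L\cup R$. They contain an edge of $G_4$, and again this edge was not deleted.

\textbf{Case (iii):} $|S\cap R_2|\leq 1$ and $|S\cap R_3|=2$.

If $S$ meets $R_1$ then it contains an added edge. Otherwise $S$ has four vertices in $L\cup R_2$, at most one of them in $R_2$. By Lemma \ref{struct:lem} (i) they contain a monochromatic triangle. This triangle misses $R_1$, so it is not special and was not deleted. \qed

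\medskip
We turn next to the count. The class sizes were chosen so that most terms of the sum in Theorem \ref{good:thm} are negligible.

\medskip
\emph{Proof of Lemma \ref{count:lem}:} For a vertex $v$, let $\rho(v)$ be the number of red pairs joining $v$ to the opposite side, and let $\beta(v)$ be the number of blue pairs joining $v$ to its own side. Then $d(v)=2n-1+\rho(v)-\beta(v)$, so with $N=4n$ we have
\[
d(v)-\frac{N-1}{2}=\rho(v)-\beta(v)-\frac12.
\]
The table below is read off from (E1)--(E3). The values of $\beta(v)$ are too large by one when $v\in B\cup X_2\cup X_3$, since $v$ is not its own neighbour.
\[
\begin{array}{c|lc|lc}
\textrm{class of }v&\textrm{red, opposite side}&\rho(v)&\textrm{blue, own side}&\beta(v)\\ \hline
A&X_1\cup X_2\cup X_3\cup X_4&22t&B&16t\\
B&X\cup Y&60t&A\cup B\cup C&60t\\
C&Y&16t&B&16t\\
X_1&A\cup B&17t&X_6\cup X_2&17t\\
X_2&A\cup B&17t&X_1\cup X_2\cup X_3&17t\\
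X_3&A\cup B&17t&X_2\cup X_3\cup X_4&17t\\
X_4&A\cup B&17t&X_3\cup X_5&17t\\
X_5&B&16t&X_4\cup X_6&16t\\
X_6&B&16t&X_5\cup X_1&16t\\
Y_j&B\cup C&59t&Z_j&59t\\
Z_j&\emptyset&0&Y_j&t/100\\
L_0,\,R_0&\emptyset&0&\emptyset&0
\end{array}
\]
Up to an error $O(1)$, the quantity $d(v)-(N-1)/2$ therefore equals $6t$ on $A$, equals $-t/100$ on $Z$, and is zero elsewhere. Consequently
\[
\frac12\sum_v\left(d(v)-\frac{N-1}{2}\right)^2=\frac12\left(t\,(6t)^2+94400t\left(\frac{t}{100}\right)^2\right)+O(t^2),
\]
which is $(18+4.72)\,t^3+O(t^2)$. Since $N(N-1)(N-5)/24=\frac83n^3+O(t^2)$, the lemma follows from Theorem \ref{good:thm}. \qed

\medskip
We finish with the structural lemma, which does not depend on the class sizes.

\medskip
\emph{Proof of Lemma \ref{struct:lem}:}

(i) Let $S$ be such a set. Suppose first that it has a vertex $v\in R_0$. Then $v$ is blue to the other three vertices, which lie in $L$. Either these three form a red triangle, or two of them form a blue triangle with $v$.

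So let $S\subseteq L$. All pairs in $L\setminus B$ are red, so we may assume that $S$ contains distinct vertices $b,b'\in B$. A third vertex in $A\cup B\cup C$ would form a blue triangle with $b$ and $b'$. If there is none then the other two vertices lie in $L_0$, and they form a red triangle with $b$.

(ii) If this fails then there is a pentagon $S$. By (i) we have $|S\cap L|\leq 3$.

Suppose that $|S\cap L|$ is 2 or 3, so that one of the sides contains exactly two vertices of $S$. Given any two vertices of a pentagon, each has a red neighbour among the remaining three that is blue to the other. Hence there are $u,v\in S\cap L$ and $x,y\in S\cap R$ with $ux,vy$ red and $uy,vx$ blue. In particular neither of the red neighbourhoods of $u$ and $v$ in $R$ contains the other. By (E3) the only possible neighbourhoods are
\[
\emptyset,\qquad X_1\cup X_2\cup X_3\cup X_4,\qquad Y,\qquad X\cup Y.
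\]
So we may assume that $u\in A$ and $v\in C$, and then $x\in X$ and $y\in Y$. But now $uv$ and $xy$ are red, so $uxyv$ is a red 4-cycle. A pentagon contains no such cycle.

Thus $|S\cap L|\leq 1$, and we can choose $v\in S$ with $S\setminus\{v\}\subseteq R$. Label the blue 5-cycle as $vx_1x_2x_3x_4$. Two vertices in the same class are joined in the same colour to every third vertex. No two vertices of a pentagon have this property, so $x_1,x_2,x_3,x_4$ lie in four different classes.

By (E2), a blue path in $R$ through four different classes passes through four consecutive classes $X_i$. So $x_1\in X_i$ and $x_4\in X_{i+3}$ for some $i$. No vertex of $R$ is blue to both of these classes, and hence $v\in L$. As $v$ is blue to $x_1\in X$ and red to $x_2\in X$, (E3) gives $v\in A$. But then $x_1,x_4\in X_5\cup X_6$, which is impossible since their indices differ by 3.

(iii) Let the set be $\{a,x,y,u,v\}$, where $a\in A$, $x\in X_1$ and $y\in X_4$. By (E1)--(E3), the red neighbours in $\{a,x,y\}$ of any other vertex are as follows.
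\[
\begin{array}{l|l}
\textrm{vertex in}&\textrm{red to}\\ \hline
A\cup X_1\cup X_4&a,\ x,\ y\\
X_2&a,\ y\\
X_3&a,\ x\\
B\cup Y\cup Z\cup R_0&x,\ y\\ \hline
C\cup L_0&a\\
X_5&x\\
X_6&y
\end{array}
\]
If $u\in A\cup X_1\cup X_4$ then $u$ lies in a red triangle with two vertices from the same class, and this triangle is not special. If $u$ belongs to one of the next three rows then it forms a red triangle with two of $a,x,y$. This triangle is not special because $u\notin A\cup X_1\cup X_4$. The same applies to $v$.

We may therefore assume that $u$ and $v$ both belong to the last three rows, so that each has exactly one red neighbour in $\{a,x,y\}$. If $uv$ is blue then some vertex of $\{a,x,y\}$ is blue to both $u$ and $v$, giving a blue triangle. Finally, suppose that $uv$ is red. All pairs between two different sets among $C\cup L_0$, $X_5$ and $X_6$ are blue, so $u$ and $v$ belong to the same row. They form a red triangle with their common red neighbour in $\{a,x,y\}$, and this triangle is not special. \qed

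\section{Conclusion}
The gain in Theorem \ref{main:thm} comes from comparing three quantities. Discarding the special triples saves $25t^3$ edges, the irregularity of $A$ costs $18t^3$, and the irregularity of $Z$ costs $4.72\,t^3$. The last of these can be made as small as we like. If $Y$ is split into $m$ equal classes instead of 1600, each with its own class $Z_j$ of size $59t$, then the cost is $7552\,t^3/m$, provided that the sides are large enough to hold these classes. With our other class sizes the balance is favourable only when $m>1000$. This is why the improvement in density is so small. We have not tried to optimise it, and we have no reason to think that our construction is extremal.

The argument says nothing about $K_4^{(3)}$, since it relies on the large supply of 5-covers coming from colourings with no pentagon. Whether $\pi(K_4^{(3)})=5/9$ is now the only undecided case of Conjecture \ref{turan:conj}.

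\end{document}
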